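\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\mathsf{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\wt}{wt}

\title{Strongly Polynomial Frame Scaling\\ with Optimal Dependence on the Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
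Given vectors $u_1,\dots,u_n$ spanning $\R^d$, marginals $c\in\R^n_{++}$ and a precision $\eps>0$, frame scaling asks for a linear map and a rescaling of each vector that make the vectors isotropic with squared norms $c$, up to error $\eps$. Dadush and Ramachandran (SODA 2024) solved this problem in strongly polynomial time, using $O(n^3\log(n/\eps))$ iterations and a rounding oracle. We improve the dependence on $\eps$ exponentially. Our algorithm is deterministic, takes $O(n\log n+\log\log(1/\eps))$ iterations, and performs $O(n^4\log^2 n+n^{\omega}\log\log(1/\eps))$ arithmetic operations in total, with no assumption on the conditioning of the input. We prove that this dependence on $\eps$ is optimal in the real model, already for six vectors in the plane. The algorithm keeps the bit complexity polynomial without a rounding oracle, which settles a question of Dadush and Ramachandran. The main step is a contraction procedure which, in at most $n$ rounds, turns a solution of inverse polynomial precision into a point from which Newton's method converges quadratically.
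\end{abstract}

\section{Introduction}

This paper concerns the arithmetic complexity of the following problem.

\begin{definition}[Frame Scaling]\label{d:problem}
A \textbf{frame} is a matrix $U=(u_1,\dots,u_n)\in\R^{d\times n}$ of rank $d$. The input is a frame $U$, marginals $c\in\R^n_{++}$ with sum $d$, and a precision $\eps>0$. The task is to find $L\in\R^{d\times d}$ and $r\in\R^n$ for which the vectors $v_j:=Lu_jr_j$ satisfy
\[
\Big\|\sum_{j=1}^n v_jv_j^\Tr-I_d\Big\|_F^2+\sum_{j=1}^n\big(\|v_j\|_2^2-c_j\big)^2\le\eps^2 .
\]
\end{definition}

The case $c=\frac dn1_n$ is called the Forster transform. It is used in communication complexity \cite{For}, subspace recovery \cite{HM} and halfspace learning \cite{DTK}. Whether solutions exist depends only on $c$ and the matroid of $U$.

\begin{theorem}[\cite{Bar,GGMS}]\label{t:exist}
A solution exists for every $\eps>0$ if and only if $\sum_{j\in T}c_j\le\rk(U_T)$ for all $T\subseteq[n]$.
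\end{theorem}

In this case $(U,c)$ is \emph{feasible}. A set $T$ violating the inequality is a \emph{certificate of infeasibility}.

Algorithms based on convex optimization \cite{HM,AKS,JLT} have running times that depend on the bit complexity or the conditioning of $U$. Diakonikolas, Tzamos and Kane \cite{DTK} removed this dependence for the Forster transform, at a cost polynomial in $1/\eps$. Dadush and Ramachandran \cite{DR} then handled all marginals in $O(n^3\log(n/\eps))$ iterations, by extending the matrix scaling algorithm of Linial, Samorodnitsky and Wigderson \cite{LSW}. Their algorithm calls a rounding oracle to control the size of its numbers, and they asked whether the oracle can be avoided \cite[Section 7]{DR}.

We determine the optimal dependence on $\eps$, and we attain it without the oracle. As in \cite{DR}, a solution is represented by the squared right scaling $z=(r_1^2,\dots,r_n^2)$, and $L=(U\diag(z)U^\Tr)^{-1/2}$ is left implicit. Let $\omega\in(2,3]$ be any exponent for which $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations.

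\begin{theorem}[Main Theorem (Informal)]\label{t:informal}
There is a deterministic strongly polynomial algorithm that outputs an $\eps$-approximate scaling $z\in\R^n_{++}$ if $(U,c)$ is feasible, and a certificate of infeasibility otherwise. It takes $O(n\log n+\log\log(1/\eps))$ iterations and a total of
\[
O\big(n^4\log^2n+n^\omega\log\log(1/\eps)\big)
\]
operations $+,-,\times,/$ and comparisons. Conversely, every algorithm with these operations needs $\Omega(\log\log(1/\eps))$ of them, even for the Forster transform with $d=2$ and $n=6$.
\end{theorem}

The theorem covers all inputs, including feasible ones that have no exact scaling. The operation bound of \cite{DR} is at least of order $n^4\log n\log(n/\eps)$ for every $d$, so our bound is never larger. We do not claim that the dependence on $n$ is optimal.

\subsection{Techniques}

The squared norms produced by $z$ are the leverage scores $\ell^z$, so we must solve $\ell^z=c$. In logarithmic coordinates the Jacobian of this system is a graph Laplacian. The natural way to obtain $\log\log(1/\eps)$ convergence is Newton's method. The obstacle is that the graph may have cuts of weight $\eps$ or smaller. The usual guarantee of quadratic convergence then applies only once the problem is already solved.

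We therefore compare the error on each set of coordinates with the weight of its own cut. We call $z$ a \emph{warm start} if the ratio is at most $1/\poly(n)$ for every set, where cuts lighter than about $\eps$ are rounded up. In Section~\ref{s:newton} we show that Newton's method converges quadratically from a warm start, with constants that depend only on $n$.

The main work is to find a warm start, since the cut weights can lie on $n$ widely separated scales. We begin with a solution of error $1/\poly(n)$ and contract the heavy edges. Up to a third-order error, the remaining problem is a flow problem on a \emph{directed} network: find $y$ such that the flow $a_{CD}y_D/y_C$ meets given demands. The size of the largest flow value can be read off from the demands and the maximum geometric mean of a cycle. We jump directly to this scale, solve the flow problem to relative error $1/\poly(n)$, and contract again. A monotonicity property of leverage scores shows that later rounds do not spoil earlier ones. Thus at most $n$ low-precision computations give a warm start, whatever the value of $\eps$.

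The initial solution of error $1/\poly(n)$ could be taken from \cite{DR}. To lower the dependence on $n$ and to avoid the rounding oracle, we compute it differently. An augmenting path algorithm writes $c$ approximately as an average of bases, all of which have volume within a factor $2^{\poly(n)}$ of the maximum under a common scaling. This confines the search to a box of polynomial radius in logarithmic coordinates, where a cutting plane method takes $O(n\log n)$ steps.

\subsection{Relation to Previous Work}

\textbf{Dependence on the Precision}: To our knowledge, every previous polynomial bound for general frame scaling grows at least linearly in $\log(1/\eps)$. General methods of real algebraic geometry achieve $\log\log(1/\eps)$, but their cost is exponential in the number of variables \cite{Ren92}. Lower bounds of order $\log\log(1/\eps)$ are known for roots of polynomials \cite{Ren87} and for square roots \cite{BMST}. Ours is a degree argument of the same kind, applied to an explicit family of frames.

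\textbf{Second-Order Methods}: The Laplacian structure was exploited for matrix scaling in \cite{CMTV,ALOW} and for frames by Jambulapati, Li and Tian \cite{JLT}. Their box-constrained Newton methods converge linearly, at a rate depending on the condition number of the solution. On well-conditioned inputs and at moderate precision, the algorithm of \cite{JLT} is faster than ours.

\textbf{Contraction}: Contracting arcs of large flow and jumping to the next scale is the strategy of strongly polynomial minimum cost flow algorithms \cite{Tar,Orl}. Contraction of maximum mean cycles appears in max-balancing \cite{SS}, and heavy coordinates are frozen scale by scale in the matrix balancing algorithm of \cite{ORY}. Our contributions are the reduction from frames to a directed network and the proof that contraction ends in the region of quadratic convergence. The monotonicity of leverage scores was already central in \cite{DR}, which also uses locally optimal subdeterminants \cite{Knu}.

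\textbf{Augmenting Paths}: Our first phase combines capacity scaling \cite{EK} with the exchange graphs used for matroid polytope membership \cite{Cun} and valuated matroid intersection \cite{Mur}. We control multiple exchanges by making the exchange matrix nearly triangular, an idea used for determinant maximization by Brown, Laddha, Pittu, Singh and Tetali \cite{BLPST}.

\textbf{Bit Size}: Exact Newton steps would multiply the bit length by $\poly(n)$ each time. We use the inverse-free variant of Ulm \cite{Ulm} and Hald \cite{Hal}, arranged so that each step is a polynomial map of constant degree. The resulting bit bound is polynomial in $\log(1/\eps)$, whereas the rounding oracle gives \cite{DR} a linear one.

\subsection{Strongly Polynomial Time without Rounding}

We count exact operations $+,-,\times,/$ and comparisons on real numbers. A procedure has \emph{polynomial size} if, on rational input, every number it computes has bit complexity polynomial in the input length and $\log(1/\eps)$. Linear systems are solved with polynomial size as in \cite{Edm}. There is no floor operation. A number of absolute value at most $2^k$ can still be rounded to a multiple of $2^{-k}$ by $O(k)$ steps of bisection. This is what we mean by rounding below, and its cost is included in our bounds.

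\subsection{Notation}

We assume $n\ge2$ and $\eps\le1/4$, and $\log$ has base two. We write $Z=\diag(z)$, $x(S)=\sum_{j\in S}x_j$ and $\overline S=[n]\setminus S$. The entrywise product is $\circ$.

In a directed graph with positive arc weights, the weight $\wt(p)$ of a path or cycle is the \emph{product} of its arc weights. A \emph{potential} is a positive vector $y$ for which all rescaled weights $\wt(i,j)y_j/y_i$ are at most $1$. It exists if and only if no cycle has weight above $1$. We run shortest path algorithms in multiplicative form, so no logarithms are computed. For a flow $u$, the vector $\dv u$ is inflow minus outflow.

Throughout, $\theta:=2^{-K_0\lceil\log n\rceil}$, where the integer $K_0$ is a sufficiently large absolute constant. We write $X\lesssim Y$ if $X\le n^{C}Y$ for an absolute constant $C$ that does \emph{not} depend on $K_0$. Thus $K_0$ is chosen last, and for example $X\lesssim\theta Y$ implies $X\le\sqrt\theta\,Y$. Finally, $\tau$ is the largest number of the form $2^{-2^k}$ with $\tau\le\min\{\eps,\theta^5\}$. It is found by $\log\log(1/\tau)=O(\log\log(n/\eps))$ squarings.

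\subsection{Organization}

Section~\ref{s:main} states the algorithm and the guarantees of its three components. These are proved in Sections~\ref{s:newton}, \ref{s:warm} and~\ref{s:coarse}, and combined in Section~\ref{s:together}. Section~\ref{s:lower} proves the lower bound. Appendix~\ref{s:vaidya} verifies that the cutting plane method fits our model.

\section{Main Algorithm and Analysis}\label{s:main}

\begin{definition}
For $z\in\R^n_{++}$ let $P:=Z^{1/2}U^\Tr(UZU^\Tr)^{-1}UZ^{1/2}$. The \emph{leverage scores} are $\ell^z_j:=P_{jj}$, and the \emph{error} is $e^z:=\ell^z-c$.
\end{definition}

With $L=(UZU^\Tr)^{-1/2}$, the condition in Definition~\ref{d:problem} becomes $\|e^z\|_2\le\eps$. The next fact follows by differentiating and using $P^2=P$.

\begin{fact}\label{f:hessian}
Let $F(x):=\ln\det(U\diag(\exp x)U^\Tr)$. At $x=\ln z$, the gradient of $F$ is $\ell^z$ and the Hessian is $\cL:=\diag(\ell^z)-P\circ P$. This is the Laplacian with edge weights $P_{jk}^2$, and $0\preceq\cL\preceq I$.
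\end{fact}

We will work in coordinates given by a \emph{basis}, meaning a set $B\subseteq[n]$ with $U_B$ invertible.

\begin{definition}\label{d:tableau}
Let $W:=U_B^{-1}U$, with rows indexed by $B$, and let $V:=Z_B^{-1/2}WZ^{1/2}$. The columns of $V$ in $B$ form the identity. The other columns form the \emph{tableau} $A=A^{B,z}\in\R^{B\times\overline B}$, so that $A_{ij}^2=W_{ij}^2z_j/z_i$. The \emph{volume} of $B$ is $\vol_z(B):=\det(U_B)^2\prod_{i\in B}z_i$. A set $T$ is \emph{closed} for $B$ if $W_{ij}=0$ whenever $i\in B\setminus T$ and $j\in T$.
\end{definition}

Square roots appear only in the analysis. A closed set satisfies $\rk(U_T)=|B\cap T|$. For $I\subseteq B$ and $J\subseteq\overline B$ of equal size, Cramer's rule and the Cauchy--Binet formula give
\begin{equation}\label{e:vol}
\vol_z\big((B\setminus I)\cup J\big)=\det(A_{I,J})^2\vol_z(B),\qquad \det(UZU^\Tr)=\sum_{B}\vol_z(B).
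\end{equation}

\begin{lemma}[\cite{Knu}; see also {\cite[Section 3.1]{DR}}]\label{l:basis}
Given $z$, a basis with $|A_{ij}|\le2$ for all $i,j$ can be found in $O(n^4\log n)$ operations and polynomial size.
\end{lemma}
\begin{proof}
We have $\det P_{B,B}=\vol_z(B)/\det(UZU^\Tr)\le1$. Build $B$ greedily, maximizing the principal minor of $P$ at each step. After $k<d$ steps the Schur complement is a projection of trace $d-k\ge1$, so in the end $\det P_{B,B}\ge n^{-d}$. Then exchange $i$ for $j$ as long as some $|A_{ij}|>2$. By \eqref{e:vol} this happens $O(d\log n)$ times.
\end{proof}

For $S\subseteq[n]$ and a matrix $X$ whose rows and columns are indexed by subsets of $[n]$, put
\[
(\partial_SX)_{jk}:=X_{jk}\big(1_S(k)-1_S(j)\big).
\]
This is a commutator with $\diag(1_S)$, so $\partial_S(XY)=(\partial_SX)Y+X(\partial_SY)$. The \emph{cut weight} of $S$ is $w(S):=\|\partial_SA\|_F^2$. The following identity expresses the leverage of $S$ through the entries that cross its cut.

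\begin{fact}\label{f:cut}
For $\zeta\in\R^n_{++}$ let $M(\zeta):=V\diag(\zeta)V^\Tr$. Then
\[
\ell^{z\circ\zeta}(S)-|B\cap S|=\big\langle M(\zeta)^{-1}V\diag(\zeta),\ \partial_SV\big\rangle .
\]
\end{fact}
\begin{proof}
The matrix $(M(\zeta)^{-1}V\diag(\zeta))\circ V$ has column sums $\ell^{z\circ\zeta}$ and row sums $1$.
\end{proof}

\begin{definition}[Warm Start]\label{d:warm}
A pair $(B,z)$ is a \emph{warm start} if $|A_{ij}|\le3$ for all $i,j$, and
\[
|e^z(S)|\le\sqrt\theta\,\max\{w(S),\tau\}\qquad\text{for all }S\subseteq[n].
\]
\end{definition}

\begin{algo}[Main]\label{a:main}\leavevmode
\begin{enumerate}
\item Find $z$ with $\|e^z\|_1\le\theta^6$, or output a certificate (Theorem~\ref{t:coarse}).
\item Find a basis $B$ with $|A^{B,z}_{ij}|\le2$ for all $i,j$ (Lemma~\ref{l:basis}).
\item If some set $T$ is closed for $B$ and has $c(T)>|B\cap T|$, output $T$.
\item Change $z$ so that $(B,z)$ is a warm start (Theorem~\ref{t:warm}).
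\item Run the Newton iteration and output the result (Theorem~\ref{t:newton}).
\end{enumerate}
\end{algo}

\begin{theorem}\label{t:main}
If $(U,c)$ is feasible, Algorithm~\ref{a:main} outputs $z\in\R^n_{++}$ with $\|\ell^z-c\|_2\le\eps$. Otherwise it outputs $T$ with $c(T)>\rk(U_T)$. It performs $O(n\log n)$ augmentations, $O(n\log n)$ cutting plane steps, at most $n$ contraction rounds and $O(\log\log(n/\eps))$ Newton steps. The total number of operations is $O(n^4\log^2n+n^\omega\log\log(1/\eps))$. If the entries of $U$ and $c$ have bit complexity $b$, then all computed numbers have bit complexity $\poly(n,b,\log(1/\eps))$.
\end{theorem}

The proof is in Section~\ref{s:together}. It rests on the following three results, each given by a deterministic procedure of polynomial size.

\begin{theorem}\label{t:newton}
Given a warm start, a scaling $z'$ with $\|e^{z'}\|_2\le\tau$ can be computed in $O(n^3+n^\omega\log\log(1/\tau))$ operations.
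\end{theorem}

\begin{theorem}\label{t:warm}
Suppose that $\|e^z\|_1\le\theta^6$, that $|A^{B,z}_{ij}|\le2$ for all $i,j$, and that $c(T)\le|B\cap T|$ for every closed set $T$. Then a warm start can be computed in $O(n^4\log^2n+n\log n\log\log(1/\tau))$ operations.
\end{theorem}

\begin{theorem}\label{t:coarse}
In $O(n^4\log^2n)$ operations one can compute either a certificate of infeasibility or a scaling $z$ with $\|e^z\|_1\le\theta^6$.
\end{theorem}

\section{Quadratic Convergence from a Warm Start}\label{s:newton}

In this section we prove Theorem~\ref{t:newton}. Fix a warm start $(B,z)$, with matrices $V,A,P$ and $\cL$ taken at $z$. We look for a multiplier $\zeta$ near $1_n$ that solves
\[
e^{z\circ\zeta}+\tau(\zeta-1_n)=0 .
\]
The second term makes the system nonsingular and costs an error of at most $\tau$. We first rewrite the system so that it is well conditioned, and then describe the iteration.

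\subsection{Normalizing the Equations}

Form a graph on $\{0\}\cup[n]$, with an edge $\{i,j\}$ of weight $A_{ij}^2$ for $i\in B$ and $j\notin B$, and an edge $\{0,j\}$ of weight $\tau$ for every $j$. Take a maximum weight spanning tree. For a tree edge $f$, let $w_f$ be its weight, and let $S_f$ be the side of its fundamental cut that avoids $0$. No edge leaving $S_f$ is heavier than $f$, so
\begin{equation}\label{e:tree}
\tau\le w_f\le9,\qquad w(S_f)\le n^2w_f .
\end{equation}
For any $S\subseteq[n]$, the vector $1_S$ is a signed sum of the $1_{S_f}$ over the tree edges $f$ leaving $S$. Our system is therefore equivalent to $\Psi(\zeta)=0$, where
\[
\Psi_f(\zeta):=\frac1{w_f}\Big(e^{z\circ\zeta}(S_f)+\tau\sum_{j\in S_f}(\zeta_j-1)\Big).
\]
In this section $\|\cdot\|$ denotes the $\ell_\infty$ norm and the operator norms induced by it.

We also need a matrix norm that respects the scales of the cuts. For $j\ne k$ in $[n]$, let $\nu_{jk}$ be the least value of $\sqrt{w_f}$ on the tree path from $j$ to $k$, and let $\nu_{jj}:=3$. Define
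\[
\|X\|_*:=3n\max_{j,k}|X_{jk}|/\nu_{jk}.
\]
Since $\min\{\nu_{jk},\nu_{kl}\}\le\nu_{jl}$, we have $\nu_{jk}\nu_{kl}\le3\nu_{jl}$, so this norm is submultiplicative. Maximality of the tree gives $\|V\|_*\le3n$. If $S_f$ separates $j$ from $k$, then $\nu_{jk}^2\le w_f$. Hence
\begin{equation}\label{e:star}
\|\partial_{S_f}X\|_F\le\sqrt{w_f}\,\|X\|_* .
\end{equation}

The algorithm will replace $M(\zeta)^{-1}$ by a symmetric approximation $Y$. With $K:=V^\Tr YV$, define a vector $\psi(\zeta,Y)$ and a matrix $J(\zeta,Y)$ by
\begin{align*}
w_f\,\psi_f(\zeta,Y)&:=|B\cap S_f|-c(S_f)+\big\langle YV\diag(\zeta),\partial_{S_f}V\big\rangle+\tau\sum_{j\in S_f}(\zeta_j-1),\\
w_f\,(J(\zeta,Y)h)_f&:=\sum_{j\in S_f,\,k\notin S_f}K_{jk}^2(\zeta_kh_j-\zeta_jh_k)+\tau h(S_f).
\end{align*}
For $Y=M(\zeta)^{-1}$ we have $\psi=\Psi(\zeta)$ by Fact~\ref{f:cut}. We also have $J=D\Psi(\zeta)$. Indeed, in this case $\ell_j=\zeta_jK_{jj}$ and $K_{jj}=\sum_k\zeta_kK_{jk}^2$, so the derivative of $\ell_j$ along $h$ is $\sum_kK_{jk}^2(\zeta_kh_j-\zeta_jh_k)$. The terms with $j,k\in S_f$ cancel.

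\begin{lemma}\label{l:conditioning}
We have $\|\Psi(1_n)\|\lesssim\sqrt\theta$. On the box $\|\zeta-1_n\|\le\theta^{1/4}$:
\begin{enumerate}
\item $\|M(\zeta)^{-1}\|_*\lesssim1$;
\item $\|D\Psi\|,\|D^2\Psi\|\lesssim1$, and for $\|Y\|_*\lesssim1$ the maps $\psi,J$ are Lipschitz in $Y$ with constant $\lesssim1$ with respect to $\|\cdot\|_*$;
\item $\|D\Psi(\zeta)^{-1}\|\lesssim1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bound on $\Psi(1_n)$ follows from Definition~\ref{d:warm} and \eqref{e:tree}.

(1) Let $M:=M(1_n)=I+AA^\Tr\succeq I$. By the product rule, $\partial_S(M^{-1})=-M^{-1}(\partial_SM)M^{-1}$. So \eqref{e:star} gives $\|\partial_{S_f}(M^{-1})\|_F\lesssim\sqrt{w_f}$. Taking $f$ to be the lightest edge between $j$ and $k$ shows $|(M^{-1})_{jk}|\lesssim\nu_{jk}$, and the diagonal entries are at most $1$. This proves the claim at $1_n$. Since $\|M(\zeta)-M\|_*\lesssim\theta^{1/4}$, the Neumann series extends it to the box.

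(2) Apart from constants and the terms containing $\tau\le w_f$, each term of $w_f\psi_f$ and of row $f$ of $w_fJ$ contains two matrix entries that cross $S_f$. By \eqref{e:star} each of them supplies a factor $\sqrt{w_f}$. Thus $\psi$ and $J$ are polynomials of constant degree in the variables $\zeta_j$ and $Y_{jk}/\nu_{jk}$, whose non-constant coefficients are $\lesssim1$ in absolute value. By (1) and submultiplicativity, the first two derivatives of $\zeta\mapsto M(\zeta)^{-1}$ are $\lesssim1$ in $\|\cdot\|_*$. The chain rule now gives (2).

(3) By (2) and the Neumann series, it suffices to treat $\zeta=1_n$. We first compare the two notions of cut weight. We have $P_{B,[n]}=M^{-1}V$ and $P_{B,B}=M^{-1}$, so the product rule gives
\[
\partial_SV=M\big(\partial_SP_{B,[n]}-(\partial_SP_{B,B})V\big).
\]
Therefore $w(S)\lesssim\|\partial_SP\|_F^2=2\cdot1_S^\Tr\cL1_S$ for every $S$.

Now suppose $\|D\Psi(1_n)h\|\le1$, and put $r:=(\cL+\tau I)h$. The assumption says $|r(S_f)|\le w_f$ for all $f$. Summing over the tree edges leaving $S$ gives $|r(S)|\le w(S)+\tau|S|$ for every $S$. Let $a>0$ be an entry of $h$, let $a-\gamma$ be the next smaller element of $\{0,h_1,\dots,h_n\}$, and let $S:=\{j:h_j\ge a\}$. Then
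\[
r(S)=\sum_{j\in S,\,k\notin S}P_{jk}^2(h_j-h_k)+\tau h(S)\ge\gamma\big(1_S^\Tr\cL1_S+\tau|S|\big)\gtrsim\gamma\big(w(S)+\tau|S|\big).
\]
So $\gamma\lesssim1$. Adding at most $n$ such gaps gives $\max_jh_j\lesssim1$. The same argument applies to $-h$.
\end{proof}

\subsection{An Iteration without Divisions}

\begin{algo}[Newton]\label{a:newton}
Set $\zeta:=1_n$, $Y:=M(1_n)^{-1}$ and $H:=D\Psi(1_n)^{-1}$. Repeat the following $1+\log\log(1/\tau)$ times, and then output $z\circ\zeta$.
\begin{enumerate}
\item $Y\gets Y(2I-M(\zeta)Y)$.
\item $\zeta\gets\zeta-H\psi(\zeta,Y)$.
\item $Y\gets Y(2I-M(\zeta)Y)$.
\item $H\gets H(2I-J(\zeta,Y)H)$.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{t:newton}]
We track the quantity
\[
\xi:=\max\big\{\|\Psi(\zeta)\|,\ \|I-M(\zeta)Y\|_*,\ \|I-D\Psi(\zeta)H\|\big\}.
\]
Initially $\xi\lesssim\sqrt\theta$. Suppose that $\xi\le\theta^{1/3}$ and $\|\zeta-1_n\|\le\theta^{1/3}$ at the start of an iteration. Then $\|Y\|_*,\|H\|\lesssim1$ by Lemma~\ref{l:conditioning}. We follow the four steps, using that lemma and the identity $I-MY(2I-MY)=(I-MY)^2$.

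After step 1 we have $\|Y-M(\zeta)^{-1}\|_*\lesssim\xi^2$, and hence $\|\psi-\Psi(\zeta)\|\lesssim\xi^2$. Step 2 moves to a point $\zeta'$ with $\|\zeta'-\zeta\|\lesssim\xi$, which is still in the box. By Taylor's theorem, $\Psi(\zeta')$ differs by $\lesssim\xi^2$ from
\[
\Psi(\zeta)-D\Psi(\zeta)H\psi=(\Psi(\zeta)-\psi)+(I-D\Psi(\zeta)H)\psi .
\]
So $\|\Psi(\zeta')\|\lesssim\xi^2$. Before step 3 we have $\|I-M(\zeta')Y\|_*\lesssim\xi$, and afterwards this is $\lesssim\xi^2$. Consequently $\|J(\zeta',Y)-D\Psi(\zeta')\|\lesssim\xi^2$ and $\|I-J(\zeta',Y)H\|\lesssim\xi$. Step 4 squares the last residual, so afterwards $\|I-D\Psi(\zeta')H\|\lesssim\xi^2$.

Thus $\xi_{k+1}\le n^C\xi_k^2$ for an absolute constant $C$. For large $K_0$, induction gives $n^C\xi_k\le2^{-2^k}$ and a total movement $\|\zeta-1_n\|\lesssim\xi_0\lesssim\sqrt\theta$, so the two assumptions persist. At the end $\xi\le\tau^2$. Writing each singleton as a signed sum of sets $S_f$, we obtain $\|e^{z\circ\zeta}\|_2\lesssim\tau^2+\tau\sqrt\theta$, and hence $\|e^{z\circ\zeta}\|_2\le\tau$.

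To avoid square roots we store $\widetilde Y:=Z_B^{-1/2}YZ_B^{-1/2}$. Steps 1 and 3 keep their form, with $WZ\diag(\zeta)W^\Tr$ in place of $M(\zeta)$. Moreover
\[
V_{ij}(YV)_{ij}=z_jW_{ij}(\widetilde YW)_{ij},\qquad K_{jk}^2=z_jz_k(W^\Tr\widetilde YW)_{jk}^2 .
\]
The initialization costs $O(n^3)$. An iteration needs $O(1)$ matrix products, and $O(n^2)$ further operations for the sums over subtrees.

Finally, an iteration applies to $(\zeta,\widetilde Y,H)$ a fixed polynomial map of constant degree, whose coefficients have polynomial bit complexity. Write all entries over a common denominator. One iteration multiplies their bit length by $O(1)$ and adds a polynomial. The total growth factor is $2^{O(\log\log(1/\tau))}=\log^{O(1)}(1/\tau)$, so the procedure has polynomial size.
\end{proof}

\section{Finding a Warm Start}\label{s:warm}

In this section we prove Theorem~\ref{t:warm}. The basis $B$ stays fixed. We maintain a partition $\cP$ of $[n]$ and multiply each part by a single scalar. The first lemma says that such an update cannot change the individual leverage scores by much more than it changes their sums over the parts.

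\begin{lemma}\label{l:stable}
If $z'_j/z_j$ is constant on each part of $\cP$, then
\[
\|\ell^{z'}-\ell^z\|_1\le2n\sum_{C\in\cP}|\ell^{z'}(C)-\ell^z(C)| .
\]
\end{lemma}
\begin{proof}
Up to a multiple of $1_n$, which does not affect $\ell$, we can write $\ln z'-\ln z=\sum_k\gamma_k1_{S_k}$. Here $\gamma_k>0$, and $S_1\subset S_2\subset\cdots$ are fewer than $n$ unions of parts. Apply these moves one at a time. By Fact~\ref{f:hessian}, during move $k$ the scores in $S_k$ are non-decreasing, the others are non-increasing, and their sum is constant. So the move changes $\ell$ in $\ell_1$ norm by twice its increase of $\ell(S_k)$. As the sets are nested, no other move decreases $\ell(S_k)$. The change is therefore at most $2(\ell^{z'}(S_k)-\ell^z(S_k))$. Summing over $k$ proves the lemma.
\end{proof}

\subsection{The Contracted Network}

\begin{definition}\label{d:network}
Given $\cP$ and $z$, write $A=\bar A+E$, where $\bar A$ keeps the entries whose two indices lie in the same part. The matrices $G:=(I+\bar A\bar A^\Tr)^{-1}$ and $G':=(I+\bar A^\Tr\bar A)^{-1}$ are block diagonal, with blocks $G_C$ and $G'_C$. For distinct parts $C,D$, let $E_{CD}$ be the block of $E$ with rows $B\cap C$ and columns $D\setminus B$. Define a flow and demands by
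\[
u^z_{CD}:=\tr\big[G_CE_{CD}G'_DE_{CD}^\Tr\big],\qquad b_C:=c(C)-|B\cap C| .
\]
\end{definition}

\begin{lemma}\label{l:model}
Suppose that $|\bar A_{ij}|\le3$ for all $i,j$.
\begin{enumerate}
\item $u^z_{CD}\le\|E_{CD}\|_F^2\lesssim u^z_{CD}$.
\item If $z$ is multiplied by $y_C$ on each part $C$, then $u^z_{CD}$ is multiplied by $y_D/y_C$.
\item $|e^z(S)-(\dv u^z-b)_S|\le2\|E\|_F^3$ for every part $S\in\cP$.
\item The flow $u^z$ can be computed in $O(n^3)$ operations and polynomial size.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) holds because the eigenvalues of $G$ and $G'$ lie in $[(1+9n^2)^{-1},1]$. Item (2) holds because $\bar A$ does not change. For (4), let $\bar W$ be the block diagonal part of $W_{B,\overline B}$. The square roots in Definition~\ref{d:network} cancel if we replace $E_{CD}$ by the corresponding block of $W$, and $G,G'$ by
\[
(Z_B+\bar WZ_{\overline B}\bar W^\Tr)^{-1},\qquad (Z_{\overline B}^{-1}+\bar W^\Tr Z_B^{-1}\bar W)^{-1}.
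\]

It remains to prove (3). Let $\Gamma(A):=(I+AA^\Tr)^{-1}A$. Since $\partial_S\bar A=0$, Fact~\ref{f:cut} gives $e^z(S)+b_S=\langle\Gamma(A),\partial_SE\rangle$. To expand $\Gamma$ around $\bar A$, put
\[
\Omega_A:=\begin{pmatrix}0&-A\\A^\Tr&0\end{pmatrix},\qquad
R_A:=(I+\Omega_A)^{-1}=\begin{pmatrix}(I+AA^\Tr)^{-1}&\Gamma(A)\\-\Gamma(A)^\Tr&(I+A^\Tr A)^{-1}\end{pmatrix}.
\]
As $\Omega_A$ is skew-symmetric, $R_A$ has operator norm at most $1$. The resolvent identity reads
\[
R_A=R_{\bar A}-R_{\bar A}\Omega_ER_{\bar A}+R_{\bar A}\Omega_ER_{\bar A}\Omega_ER_A .
\]
With $\bar\Gamma:=\Gamma(\bar A)$, its upper right block is
\[
\Gamma(A)=\bar\Gamma+GEG'-\bar\Gamma E^\Tr\bar\Gamma+X,\qquad\|X\|_F\le2\|E\|_F^2 .
\]
We pair each term with $\partial_SE$. The first gives $0$, because $\bar\Gamma$ is block diagonal. The second gives $\sum_{C\ne S}(u^z_{CS}-u^z_{SC})=(\dv u^z)_S$. For the third,
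\[
\langle\bar\Gamma E^\Tr\bar\Gamma,\partial_SE\rangle=\sum_{C\ne S}\Big(\tr\big[E_{CS}^\Tr\bar\Gamma_CE_{SC}^\Tr\bar\Gamma_S\big]-\tr\big[E_{SC}^\Tr\bar\Gamma_SE_{CS}^\Tr\bar\Gamma_C\big]\Big)=0
\]
by cyclicity of the trace. The last term contributes at most $2\|E\|_F^3$ in absolute value.
\end{proof}

\subsection{Balancing the Network at One Scale}

By Lemma~\ref{l:model}, we should choose multipliers that make $\dv u\approx b$. Inverse polynomial relative error is enough. We use the following result of Ahuja, Hochbaum and Orlin, stated for complete graphs.

\begin{theorem}[\cite{AHO}]\label{t:AHO}
Let $f_{CD}$ and $f_C$, for $C,D\in[m]$, be convex functions on the integers. Then $\sum f_{CD}(p_D-p_C)+\sum f_C(p_C)$ can be minimized over integer vectors with $\|p\|_\infty\le R$ using $O(m^3\log(mR))$ operations and function evaluations.
\end{theorem}

This is a cost scaling algorithm. Its flow values are formed by adding and subtracting function values, and its labels have $O(\log(mR))$ bits. In particular it has polynomial size when the function values have a common denominator and polynomial bit complexity.

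\begin{prop}\label{p:network}
Consider a directed graph on $m\le n$ nodes with arc weights $a_{CD}>0$, in which every cycle has weight at most $1$. Let $b$ have sum $0$ and $\|b\|_1\le1$, and suppose that $b(X)\le0$ for every node set $X$ with no entering arc. In $O(n^3\log^2n)$ operations and polynomial size, one can find $y>0$ such that the flow $u_{CD}:=a_{CD}y_D/y_C$ satisfies
\[
\|u\|_1\lesssim1,\qquad\|\dv u-b\|_1\lesssim\theta^2 .
\]
\end{prop}
\begin{proof}
Let $\beta:=\theta^2$. We first locate $y$ roughly by capacity scaling \cite{EK}. Maintain a flow $\phi\ge0$, initially zero, and call $(b-\dv\phi)_D$ the deficit of $D$. The residual graph has all original arcs, and an arc $D\to C$ of weight $1/a_{CD}$ whenever $\phi_{CD}>0$. For $\delta=1,\frac12,\dots,\beta$, and while some node $D$ has deficit at least $\delta$, pick a node of negative deficit that reaches $D$. Send $\delta$ units from it to $D$ along a heaviest residual path.

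Such a node exists. The set $X$ of nodes that reach $D$ has no entering arc and no outgoing flow, so its total deficit is $b(X)\le0$. The flow stays non-negative because its values are multiples of $\delta$. Each phase starts with all deficits below $2\delta$, so it has at most $m$ augmentations. In the end $\phi\le2m$ and $\|\dv\phi-b\|_1\le2m\beta$. Augmenting along heaviest paths preserves the existence of a potential. A final potential $y^0$ gives values $u^0_{CD}:=a_{CD}y^0_D/y^0_C\le1$, with equality whenever $\phi_{CD}>0$.

For the implementation, let $\alpha\ge2$ bound all $a_{CD}^{\pm1}$, and join all ordered pairs by auxiliary arcs of weight $\alpha^{-2m}$. These create no cycle of weight above $1$, and a heaviest path uses them only if no other path exists. The weights of the heaviest paths to $D$ then form a potential for the next residual graph. After one Bellman--Ford computation, each augmentation takes $O(m^2)$ operations by Dijkstra's algorithm. Every entry of a potential is a product of fewer than $m$ arc weights, so the size is polynomial.

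Next let $q:=1+\beta$. For an integer vector $p$ put $u_{CD}(p):=u^0_{CD}q^{p_D-p_C}$ and
\[
\Phi(p):=\sum_{C,D}\big(u_{CD}(p)-\beta\phi_{CD}(p_D-p_C)\big)+\beta^4\|p\|_2^2 .
\]
For integers $t\ge0$ we have $q^t\ge(\beta t)^2/4$. Hence $\beta\phi_{CD}t\le q^t/2+2\phi_{CD}^2$ for every integer $t$. Since $u^0=1$ on the support of $\phi$, it follows that
\[
\Phi(p)\ge\tfrac12\|u(p)\|_1+\beta^4\|p\|_2^2-8m^4,\qquad\text{while}\quad\Phi(0)\le m^2 .
\]
So a global integer minimizer $p$ has $\|u(p)\|_1\le18m^4$ and $\|p\|_2\le3m^2/\beta^2$. We find one by Theorem~\ref{t:AHO}. All exponents are $n^{O(1)}$, so each function value has polynomial bit complexity and costs $O(\log n)$ operations.

Let $I_D$ and $O_D$ be the inflow and outflow of $u(p)$ at $D$. Dividing the inequalities $\Phi(p\pm1_D)\ge\Phi(p)$ by $\beta$ gives
\[
I_D/q-O_D+\beta^3(2p_D-1)\le(\dv\phi)_D\le I_D-O_D/q+\beta^3(2p_D+1).
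\]
Therefore $|(\dv u(p)-\dv\phi)_D|=O(m^4\beta)$. We output $y_C:=y^0_Cq^{p_C}$.
\end{proof}

\subsection{Contraction}

The \emph{scale} of a network $(u,b)$ is the maximum of $\|b\|_1$ and the geometric means of $u$ along directed cycles. By Lemma~\ref{l:model}(2), it does not change when the parts are rescaled.

\begin{algo}[Contract]\label{a:contract}
Let $\cP_0$ be the partition into singletons, $z^0:=z$ and $\Delta_0:=\theta^4$. For $t=0,1,\dots$, as long as $\Delta_t>\tau$, do the following.
\begin{enumerate}
\item Among the pairs $(i,j)$ with $A_{ij}^2\ge\theta\Delta_t$ at $z^t$, choose a maximal set that forms a forest on the parts of $\cP_t$. Merge along this forest to obtain $\cP_{t+1}$.
\item Keep one part of $\cP_t$ fixed in each tree. Rescale the other parts so that each chosen $A_{ij}^2$ is rounded up to a multiple of $\theta^8\Delta_t$. Call the result $\hat z^t$.
\item Divide $\hat z^t$ on each part of $\cP_{t+1}$ by its first coordinate in that part, obtaining $\check z^t$. Compute the network $(a,b)$ of $\cP_{t+1}$ at $\check z^t$, and let $s$ be its scale. Let $\Delta_{t+1}$ be the least power of two that is at least $\max\{s,\tau\}$.
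\item Apply Proposition~\ref{p:network} to $(a/\Delta_{t+1},b/\Delta_{t+1})$, omitting arcs of weight zero. Multiply $\check z^t$ by $y_C$ on each part $C$, obtaining $z^{t+1}$.
\end{enumerate}
At the first index $t_*$ with $\Delta_{t_*}=\tau$, output $\hat z^{t_*}:=z^{t_*}$.
\end{algo}

The rounding in step 2 and the division in step 3 serve only to bound the bit complexity.

\begin{lemma}\label{l:invariant}
Algorithm~\ref{a:contract} stops with $t_*\le n$, and $\Delta_0\ge\Delta_1\ge\dots\ge\Delta_{t_*}$. For every $t\le t_*$, the tableau at $\hat z^t$ has entries of absolute value at most $3$, and
\begin{equation}\label{e:invariant}
|e^{\hat z^t}(C)|\lesssim\theta^2\Delta_t\qquad\text{for all }C\in\cP_t .
\end{equation}
\end{lemma}
\begin{proof}
Step 2 changes each chosen $A_{ij}^2$ by a factor at most $1+\theta^7$. So $\hat z^t/z^t$ is constant on the parts of $\cP_t$ and lies in $1\pm O(n\theta^7)$. For $t=0$, the entry bound and \eqref{e:invariant} now follow from the hypotheses of Theorem~\ref{t:warm} and from $\cL\preceq I$.

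Suppose they hold for some $t<t_*$. By maximality of the forest, all entries between different parts of $\cP_{t+1}$ have $A_{ij}^2\le2\theta\Delta_t$ at $\hat z^t$. By Lemma~\ref{l:model}(1) and (3) and by \eqref{e:invariant}, the network of $\cP_{t+1}$ at $\hat z^t$ has $\|u\|_1,\|b\|_1\lesssim\theta\Delta_t$. Hence $s\lesssim\theta\Delta_t$, which gives $\Delta_{t+1}\le\Delta_t\le\theta^4$.

By Lemma~\ref{l:model}(1), a union of parts with no entering arc is closed for $B$, so its total demand is at most $0$. Thus Proposition~\ref{p:network} applies. The flow $u$ at $z^{t+1}$ satisfies
\begin{equation}\label{e:solved}
\|u\|_1\lesssim\Delta_{t+1},\qquad\|\dv u-b\|_1\lesssim\theta^2\Delta_{t+1}.
\end{equation}
Passing to $\hat z^{t+1}$ changes $u$ by factors $1\pm O(n\theta^7)$, so \eqref{e:solved} holds there too. By Lemma~\ref{l:model}(1), $\|E\|_F^2\lesssim\Delta_{t+1}\le\theta^4$. The entries of $\bar A$ are the same as at $\hat z^t$, so the entry bound persists. Lemma~\ref{l:model}(3) gives
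\[
|e^{\hat z^{t+1}}(C)|\lesssim\theta^2\Delta_{t+1}+\Delta_{t+1}^{3/2}\le2\theta^2\Delta_{t+1}.
\]
The hidden constant comes only from Lemma~\ref{l:model} and Proposition~\ref{p:network}, so it does not grow with $t$.

Finally, suppose that $\Delta_{t+1}>\tau$, so that $s>\Delta_{t+1}/2$. Then either some cycle has geometric mean above $\Delta_{t+1}/2$, or $\|\dv u\|_1\ge\Delta_{t+1}/4$ by \eqref{e:solved}. In both cases some $u_{CD}\gtrsim\Delta_{t+1}$ at $z^{t+1}$. By Lemma~\ref{l:model}(1), some entry of $E_{CD}$ has square at least $\theta\Delta_{t+1}$. So every round after the first merges two parts, and $t_*\le n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:warm}]
Let $z^*:=\hat z^{t_*}$. The ratio $\hat z^{t+1}/\hat z^t$ is constant on the parts of $\cP_{t+1}$. By \eqref{e:invariant}, both scalings have error $\lesssim\theta^2\Delta_t$ on each of these parts. Lemma~\ref{l:stable} gives $\|\ell^{\hat z^{t+1}}-\ell^{\hat z^t}\|_1\lesssim\theta^2\Delta_t$. Summing over the at most $n$ remaining rounds,
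\[
\|\ell^{z^*}-\ell^{\hat z^t}\|_1\lesssim\theta^2\Delta_t\qquad\text{for all }t .
\]
Given $S\subseteq[n]$, let $t$ be the last index for which $S$ is a union of parts of $\cP_t$. The last display and \eqref{e:invariant} show that $|e^{z^*}(S)|\lesssim\theta^2\Delta_t$. If $t=t_*$, then $\Delta_t=\tau$. Otherwise $S$ separates a pair chosen in round $t$. The entry of this pair never changes after it is rounded up, so $w(S)\ge\theta\Delta_t$ at $z^*$. In both cases $|e^{z^*}(S)|\lesssim\theta\max\{w(S),\tau\}$. Hence $(B,z^*)$ is a warm start.

We now count operations. In step 2 the ratio $A_{ij}^2/(\theta^8\Delta_t)$ is $n^{O(1)}$, so each rounding costs $O(\log n)$. Karp's algorithm \cite{Kar} finds the largest geometric mean of a cycle in the form $x^{1/k}$ with $k\le n$. It takes $O(n^3)$ operations, where two roots are compared by taking powers. We do not extract this root. We find the exponent of $\Delta_{t+1}$ by binary search, using the numbers $2^{-2^i}$ and comparing $x$ with $k$-th powers. This costs $O(\log n\log\log(1/\tau))$. The rest of a round costs $O(n^3\log^2n)$, and there are at most $n$ rounds.

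For the size, note that each part of $\cP_{t+1}$ is spanned by a tree of pairs chosen in rounds $0,\dots,t$. For each such pair, $W_{ij}^2\check z^t_j/\check z^t_i$ is a dyadic rational with $O(\log(1/\tau))$ bits. So every coordinate of $\check z^t$ is a product of fewer than $n$ numbers whose bit complexity is bounded by a polynomial independent of $t$. Everything computed between $\check z^t$ and $\check z^{t+1}$ has size polynomial in that of $\check z^t$ and the input.
\end{proof}

\section{Reaching Inverse Polynomial Precision}\label{s:coarse}

In this section we prove Theorem~\ref{t:coarse}. We first find a point at which the convex objective has a polynomially bounded optimality gap. We then apply a cutting plane method.

\subsection{Bounding the Optimality Gap}

\begin{prop}\label{p:gap}
Let $N_*=n^{O(1)}$ be a power of two. In $O(n^4\log^2n)$ operations and polynomial size, one can find either a certificate of infeasibility, or $z\in\R^n_{++}$, $\bar c\in\R^n$ and an integer $\gamma=n^{O(1)}$ such that $\|\bar c-c\|_1\le2n/N_*$ and
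\[
F(\ln z+h)\ge F(\ln z)+\langle\bar c,h\rangle-\gamma\qquad\text{for all }h\in\R^n .
\]
\end{prop}

A \emph{tagged basis} is a pair $(B,o)$ with $o\in\R^n_{++}$. The \emph{exchange graph} of a multiset of tagged bases has node set $[n]$. Each member contributes an arc $i\to j$ of weight $(A^{B,o}_{ij})^2$ for every nonzero entry of its tableau, and among parallel arcs we keep the heaviest. Thus $z$ is a potential exactly when all the tableaux $A^{B,z\circ o}$ have entries of absolute value at most $1$.

Let $\lambda:=5^{-4}$ and $\Lambda:=(2500n)^n$. To \emph{augment} from $s$ to $t$, take an $s$--$t$ path $p$ that maximizes $\lambda^{|p|}\wt(p)$, where $|p|$ is its number of arcs. Assign each arc to a member that contributes it. Replace each member $(B,o)$ that receives arcs $i_1\to j_1,\dots,i_k\to j_k$ by
\[
B':=\big(B\setminus\{i_1,\dots,i_k\}\big)\cup\{j_1,\dots,j_k\},\qquad o':=o\circ(\Lambda1_{B'}+1_{\overline{B'}}).
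\]
This changes the sum of the indicator vectors of the bases by $1_{\{t\}}-1_{\{s\}}$.

\begin{lemma}\label{l:exchange}
If the exchange graph has a potential before an augmentation, then each $B'$ is a basis and the new exchange graph has a potential.
\end{lemma}
\begin{proof}
The path $p$ is simple, since $\lambda<1$ and no cycle has weight above $1$. Fix a member $(B,o)$ and number its arcs in their order along $p$. Rescale the nodes so that all arcs of $p$ have weight $1$. Let $X_{ab}$ be the rescaled tableau entry in position $(i_a,j_b)$, so that $|X_{aa}|=1$.

For $a>b$, the arc $i_a\to j_b$ closes a cycle with $p$, so $X_{ab}^2\le1$. For $a<b$, it is a shortcut that saves at least $b-a$ arcs, so $X_{ab}^2\le\lambda^{b-a}$ by the choice of $p$. Multiplying $X_{ab}$ by $5^{b-a}$ preserves the determinant and gives entries of absolute value at most $5^{-|a-b|}$. The off-diagonal absolute row sums are then at most $1/2$. Gershgorin's theorem gives
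\begin{equation}\label{e:det}
\det(X)^2\ge4^{-k}\prod_{a}X_{aa}^2 .
\end{equation}
In particular $B'$ is a basis. Inequality \eqref{e:det} is invariant under scaling of rows and columns.

Now choose a potential $z$ under which a heaviest $s$--$t$ path has rescaled weight $1$. One exists, because adding an arc $t\to s$ with the inverse weight of that path creates no cycle of weight above $1$. Under $z$, the path $p$ has weight at least $\lambda^n$, and each of its arcs has weight at most $1$. So \eqref{e:vol} and \eqref{e:det} give
\[
\vol_{z\circ o}(B')\ge(\lambda/4)^n\vol_{z\circ o}(B).
\]
On the other hand, \eqref{e:vol} and Hadamard's inequality give
\begin{equation}\label{e:hadamard}
\vol_{z\circ o}(B'')\le n^n\vol_{z\circ o}(B)\qquad\text{for every basis }B'' .
\end{equation}
Hence every basis has volume at most $\Lambda\vol_{z\circ o}(B')$, and the squared entries of $A^{B',z\circ o}$ are at most $\Lambda$. Replacing $o$ by $o'$ divides them by $\Lambda$. So $z$ is a potential for the new graph.
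\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:gap}]
If some $c_j>1$, output $\{j\}$. Otherwise maintain a multiset of $N$ tagged bases, stored with multiplicities. Start with $N=1$ and any $(B,1_n)$, whose exchange graph is acyclic. The \emph{deficit} of $j$ is $Nc_j$ minus the number of members containing $j$. The deficits sum to zero.

While some $t$ has deficit at least $1$, let $T$ be the set of nodes that reach $t$. If some $s\in T$ has negative deficit, augment from $s$ to $t$. If none does, then $T$ has positive total deficit. It is also closed for every member, so this deficit equals $N(c(T)-\rk(U_T))$, and we output $T$. When all deficits are below $1$, stop if $N=N_*$. Otherwise double all multiplicities and continue.

For each value of $N$ the deficits start below $2$. An augmentation leaves both $s$ and $t$ with deficit below $1$. So the total number of augmentations is at most $k:=n(1+\log N_*)$. At the end, the average $\bar c$ of the indicator vectors of the bases satisfies $\|\bar c-c\|_1\le2n/N_*$.

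Let $z$ be a final potential, which exists by Lemma~\ref{l:exchange}. All tags lie in $[1,\Lambda^k]^n$. By \eqref{e:vol} and \eqref{e:hadamard}, each member satisfies $\det(UZU^\Tr)\le(2n)^n\Lambda^{kd}\vol_z(B)$. So for an explicit $\gamma=O(n^3\log^2n)$,
\[
F(\ln z+h)\ge\ln\vol_z(B)+h(B)\ge F(\ln z)-\gamma+h(B).
\]
Averaging over the members gives the required inequality.

Each path, and the final potential, is found by the Bellman--Ford algorithm in $O(n^3)$ operations. An exchange of $r$ elements updates a tableau in $O(rnd)$ operations, and a path has fewer than $n$ arcs. For each pair $(i,j)$ we keep the contributed weights in a balanced search tree. An augmentation inserts and deletes fewer than $n$ tableaux, which costs $O(n^2d\log n)$. The total is $O(n^4\log^2n)$. Every arc weight is a squared ratio of two minors of $U$ times a power $\Lambda^i$ with $|i|\le k$. So the size is polynomial.
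\end{proof}

\subsection{Cutting Planes}

We use Vaidya's volumetric method in the following form. Since we need it in a model without a floor operation, a proof is included in Appendix~\ref{s:vaidya}.

\begin{prop}[after \cite{Vai,Ans}]\label{p:vaidya}
Let $\mathcal K\subseteq[-R,R]^n$ be an unknown Euclidean ball of radius $\rho$, where $R,1/\rho\le n^{O(1)}$. Suppose that an oracle, given $x\in[-R,R]^n$, either accepts $x$ or returns $a\ne0$ with $\langle a,y-x\rangle\ge0$ for all $y\in\mathcal K$. Then an accepted point can be found in $O(n\log n)$ steps, each with at most one oracle call and $O(n^3)$ other operations. The procedure has polynomial size if the oracle does.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:coarse}]
Let $\delta:=\theta^6/(8n)$, and apply Proposition~\ref{p:gap} with $N_*\ge4n/\theta^6$. If it returns no certificate, put $\mu:=\delta^2/(2\gamma)$ and
\[
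f(h):=F(\ln z+h)-F(\ln z)-\langle\bar c,h\rangle+\tfrac\mu2\|h\|_2^2 .
\]
By Fact~\ref{f:hessian}, $\mu I\preceq\nabla^2f\preceq2I$. Since $f(0)=0$ and $f(h)\ge\frac\mu2\|h\|_2^2-\gamma$, the minimizer $h^*$ satisfies $\mu\|h^*\|_2\le\delta$. Let $\mathcal K$ be the ball of radius $\rho:=\mu\delta/16$ around $h^*$, and let $R:=\delta/\mu+1$.

On a query $h$, the oracle computes $\zeta_j:=(1+h_j/2^k)^{2^k}$ by repeated squaring. Here $k=O(\log n)$ is large enough that $\|\ln\zeta-h\|_2\le\rho$. It then computes $g:=\ell^{z\circ\zeta}-\bar c+\mu h$, which is within $\rho$ of $\nabla f(h)$. It accepts if $\|g\|_2\le\delta$ and returns $-g$ otherwise. This takes $O(n^3)$ operations and has polynomial size.

Let $r:=\|h-h^*\|_2$. If the oracle rejects, then $r\ge\|\nabla f(h)\|_2/2\ge\delta/4$ and $\|g\|_2\le3r$. For $y\in\mathcal K$, strong convexity gives
\[
\langle g,h-y\rangle\ge\mu r^2-\rho r-3r\rho\ge0 .
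\]
So the oracle is valid. If it accepts, then $\mu r\le\|\nabla f(h)\|_2\le2\delta$. Hence $\|\ell^{z\circ\zeta}-\bar c\|_2\le\delta+\mu\|h\|_2\le4\delta$, and $\|e^{z\circ\zeta}\|_1\le4n\delta+2n/N_*\le\theta^6$. Proposition~\ref{p:vaidya} finds an accepted point in $O(n^4\log n)$ operations.
\end{proof}

\section{Putting it Together}\label{s:together}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Steps 1 and 2 of Algorithm~\ref{a:main} cost $O(n^4\log^2n)$, by Theorem~\ref{t:coarse} and Lemma~\ref{l:basis}. Step 3 maximizes $(c-1_B)(T)$ over the sets with no entering arc in the exchange graph of $B$. This is a maximum weight closure problem, solved by one minimum cut computation \cite{Pic} in $O(n^3)$ operations. A set output there is a certificate, because $\rk(U_T)=|B\cap T|$.

If no certificate has been output, the hypotheses of Theorem~\ref{t:warm} hold. Step 4 then produces a warm start, and by Theorem~\ref{t:newton} step 5 produces a scaling of error at most $\tau\le\eps$. Steps 1--3 do not depend on $\eps$. So in this case a solution exists for every $\eps$, and $(U,c)$ is feasible. Thus the algorithm outputs a certificate exactly on the infeasible inputs.

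We have $\log\log(1/\tau)=O(\log\log(4n)+\log\log(1/\eps))$. Adding the costs gives the stated number of operations. The iteration counts were established in the three preceding sections. The algorithm composes a constant number of procedures of polynomial size, so it has polynomial size.
\end{proof}

\section{A Matching Lower Bound}\label{s:lower}

A \emph{computation tree} performs operations $+,-,\times,/$ and branches on comparisons. We allow it to use arbitrary real constants and to depend on $\eps$.

\begin{theorem}\label{t:lower}
Let $d=2$, $n=6$ and $c=\frac131_6$. A computation tree that outputs $z\in\R^6_{++}$ with $\|\ell^z-c\|_2\le\eps$ for every feasible $U$ has depth at least $(1-o(1))\log\log(1/\eps)$ as $\eps\to0$.
\end{theorem}
\begin{proof}
For $\rho\in[3,4]$ let $\kappa:=\rho-2/\rho$, and consider the feasible frame
\[
U=\begin{pmatrix}1&1&0&0&1&\kappa-1\\0&0&1&1&1&\kappa+1\end{pmatrix}.
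\]
We first show that a solution determines $\rho^2$ up to $O(\eps)$. Merge the equal columns, to get four vectors with scalings $z_1+z_2,\ z_3+z_4,\ z_5,\ z_6$ and marginals $\frac23,\frac23,\frac13,\frac13$. Let $\pi_{ij}$ be the volumes of their six pairs, normalized to sum to $1$. By \eqref{e:vol} and Fact~\ref{f:hessian}, the leverage score of vector $i$ is $\sum_{j\ne i}\pi_{ij}$. Hence
\[
\pi_{12}-\pi_{34}=\tfrac13+O(\eps),\qquad\pi_{13}-\pi_{24}=O(\eps),\qquad\pi_{14}-\pi_{23}=O(\eps).
\]
Computing the $2\times2$ minors gives $\sqrt{\pi_{13}\pi_{24}}+\sqrt{\pi_{14}\pi_{23}}=\kappa\sqrt{\pi_{12}\pi_{34}}$. Since $|a+b-2\sqrt{ab}|\le|a-b|$, we get $1=\pi_{12}+\pi_{34}+2\kappa\sqrt{\pi_{12}\pi_{34}}+O(\eps)$. Comparing this with $1=3(\pi_{12}-\pi_{34})+O(\eps)$ yields
\[
O(\eps)=\pi_{12}-2\pi_{34}-\kappa\sqrt{\pi_{12}\pi_{34}}=\big(\sqrt{\pi_{12}}-\rho\sqrt{\pi_{34}}\big)\big(\sqrt{\pi_{12}}+\tfrac2\rho\sqrt{\pi_{34}}\big).
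\]
For small $\eps$ we have $\pi_{12}\ge1/4$, and therefore
\begin{equation}\label{e:extract}
\frac{(z_1+z_2)(z_3+z_4)}{4z_5z_6}=\frac{\pi_{12}}{\pi_{34}}=\rho^2+O(\eps).
\end{equation}

Now let the tree have depth $T$. It has $2^{O(T)}$ nodes, and each computes a rational function of $\kappa$ of degree at most $2^T$. The nonzero functions that it computes or tests have $2^{O(T)}$ zeros and poles in total. So there is a closed interval $I\subseteq[3,4]$ of length $2^{-O(T)}$ such that all $\rho\in I$ follow the same path. On $I$, the left side of \eqref{e:extract} equals $p(\kappa)/q(\kappa)$ for polynomials of degree at most $D:=6\cdot2^T$, with $q\ne0$ there. Normalize so that the maximum of $|q(\kappa)|$ over $\rho\in I$ is $1$, attained at $\rho_0$.

The function
\[
f(\rho):=\rho^D\big(p(\rho-2/\rho)-\rho^2q(\rho-2/\rho)\big)
\]
is a polynomial of degree at most $2D+2$, and $|f|=O(4^D\eps)$ on $I$. By the extremal growth of Chebyshev polynomials, $|f|=O\big((32/|I|)^{2D+2}4^D\eps\big)$ on $[-4,4]$. The point $\rho_1:=-2/\rho_0$ gives the same $\kappa$ as $\rho_0$, so
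\[
|f(\rho_1)|=|\rho_1|^D\,\big|\rho_0^2-\rho_1^2+O(\eps)\big|\ge2^{-D}.
\]
The two bounds imply $\log(1/\eps)=O(T2^T)$, which proves the theorem.
\end{proof}

Theorems~\ref{t:main} and~\ref{t:lower} together give Theorem~\ref{t:informal}. The lower bound concerns the model in which our algorithm runs, and does not address machines with a rounding oracle.

\appendix
\section{The Volumetric Method without a Rounding Oracle}\label{s:vaidya}

The argument is that of Vaidya \cite{Vai} and Anstreicher \cite{Ans}, with the size of the numbers made explicit.

\begin{proof}[Proof of Proposition~\ref{p:vaidya}]
We maintain constraints $\langle a_i,y\rangle\ge b_i$ that are valid on $\mathcal K$, with $\|a_i\|_\infty=1$, and a strictly feasible point $x$. We start with the cube and $x=0$. Define
\[
\alpha_i:=\frac{a_i}{\langle a_i,x\rangle-b_i},\quad H:=\sum_i\alpha_i\alpha_i^\Tr,\quad\sigma_i:=\alpha_i^\Tr H^{-1}\alpha_i,\quad Q:=\sum_i\sigma_i\alpha_i\alpha_i^\Tr,\quad v:=\tfrac12\ln\det H .
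\]
Then $\sum_i\sigma_i=n$, $\nabla v=-\sum_i\sigma_i\alpha_i$ and $Q\preceq\nabla^2v\preceq3Q$ \cite{Ans}. Let $s$ be a small absolute constant and a power of $1/16$. Put $\sigma:=\min\{s,\min_i\sigma_i\}$ and $\lambda:=\|\nabla v\|_{Q^{-1}}$. We keep the invariant $\lambda^2\le\sigma/4$. Multiplying the bounds $|\alpha_i^\Tr h|\le\sigma_i^{1/2}\|h\|_H$ and $|\alpha_i^\Tr h|\le\sigma_i^{-1/2}\|h\|_Q$, and using $Q\succeq\sigma H$, gives
\begin{equation}\label{e:slack}
|\alpha_i^\Tr h|\le\sigma^{-1/4}\|h\|_Q .
\end{equation}

\emph{Changing the constraints.} If $\sigma<s$, delete a constraint with $\sigma_i=\sigma$. Otherwise obtain $a$ from the oracle, or from a facet of the cube if $x$ is outside it. Add a constraint with normal $a$ whose slack is a power of two, chosen so that $s^{3/4}\le\alpha^\Tr H^{-1}\alpha\le4s^{3/4}$. There are never more than $n/s+1$ constraints.

In both cases let $t(x):=\alpha^\Tr H^{-1}\alpha$ for the constraint in question, with the old $H$. The new barrier is $v+\frac12\ln(1\pm t)$. The new value of $\sigma$ is at least $\sigma/2$, and the new $Q$ is at least $Q/2$, where for a deletion we use \eqref{e:slack}. The derivative of $\ln t$ along $h$ is at most $4\max_i|\alpha_i^\Tr h|$ in absolute value, the maximum being over old and new constraints. So by \eqref{e:slack}, the new value of $\lambda$ is $O(\sqrt\sigma+t\sigma^{-1/4})=O(\sqrt\sigma)$, with a constant independent of $s$.

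\emph{Recentering.} Within $Q$-distance $\sigma^{1/4}/100$ of $x$, the slacks change by at most one percent. There $Q(x)/2\preceq\nabla^2v\preceq4Q(x)$, and each $\sigma_i$ changes by a factor at most $2$. For small $s$ this region contains the sublevel set of $x$, which has radius at most $4\lambda$, and $\min v\ge v(x)-\lambda^2$. So $O(1)$ gradient steps in the norm of $Q(x)$ achieve $\lambda^2\le\sigma/8$. They cost $O(n^3)$ and lower $v$ by $O(s)$. In total, an addition raises $v$ by $\Omega(s^{3/4})$ and a deletion lowers it by $O(s)$. Deletions outnumber additions by at most $2n$. Hence $v\ge\Omega(k)-O(n\log n)$ after $k$ steps.

\emph{Number of steps.} For feasible $y$ let $p_i:=\alpha_i^\Tr(y-x)\ge-1$. By the invariant,
\[
\sum_i\sigma_i|p_i|\le2n+\sum_i\sigma_ip_i\le2n+\lambda\|y-x\|_Q\le2n+\tfrac12\sum_i\sigma_i|p_i| .
\]
So $\|y-x\|_H\le4n/\sigma$. Applying this to $\mathcal K$ gives $H\preceq(4n/(\sigma\rho))^2I$. Before each addition $\sigma=s$, and thus $v=O(n\log n)$. Runs of deletions have length $O(n)$. So there are $O(n\log n)$ steps.

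\emph{Size.} One step lowers $\sigma$ by at most a constant factor, so $\sigma\ge2^{-O(n)}$ and $H\preceq2^{O(n)}I$ throughout. After each recentering we may therefore round $x$ to a multiple of $2^{-Cn}$, for a large constant $C$. This keeps $\lambda^2\le\sigma/4$ and changes $v$ by at most $s$. The lower bound on $v$ gives $H\succeq2^{-O(n^2)}I$, and hence $\|x\|_\infty\le2^{O(n^2)}$. So the rounding and the choice of the slack take $O(n^3)$ operations. The iterates have $O(n^2)$ bits per coordinate, and each constraint is obtained from one iterate by one oracle call. The size is therefore polynomial.
\end{proof}

\end{document}
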